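# Local asymptotic equivalence for quantum states in the presence of repeated eigenvalues and an unknown rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the approximation, in Le Cam's sense, of $n$ copies of a $d$-dimensional quantum state by a simple limit model. The available theorems leave out two non regular situations: eigenvalues may coincide, and some may be zero or nearly zero, at unknown locations. We handle both by parametrizing the state with a block triangular factor and by shrinking the small singular values of a pilot estimate to zero. Around every state, we prove that the model is equivalent to the product of a Gaussian shift and a quantum Poisson model. The error bound is explicit, does not involve eigenvalue gaps, and vanishes on every shrinking neighbourhood. With a data-driven threshold, the equivalence becomes uniform over the whole state space. A consistent parametric bootstrap follows.

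*Keywords:* Quantum local asymptotic normality; Le Cam distance; Parameters on the boundary; Shrinkage; Purification; Bootstrap.

## 1 Introduction

Identically prepared quantum systems are the basic statistical model of tomography, metrology and device certification. Optimal inference in this model requires joint measurements on all the copies, which are hard to analyse directly. Quantum local asymptotic normality avoids this analysis. It provides physical transformations that turn the copies into a Gaussian system and back, so that any decision problem can be solved in the Gaussian model.

Two issues limit this theory. The first is the presence of repeated eigenvalues, at which the usual parametrization by eigenvalues and rotations is singular. The second is the boundary of the state space, which is where experiments aiming at low rank states operate.

Regarding the first issue, the qubit case was treated by Guţă and Kahn (2006), Hayashi and Matsumoto (2008) and Guţă, Janssens and Kahn (2008). Kahn and Guţă (2009) proved convergence in Le Cam distance in dimension $d$. Their theorem requires positive and distinct eigenvalues, and holds on polynomially shrinking neighbourhoods. Weak versions, which do not need distinct eigenvalues, were developed by Guţă and Jenčová (2007), Yamagata, Fujiwara and Gill (2013) and Fujiwara and Yamagata (2023). They do not construct channels between the models.

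Regarding the second issue, Butucea, Guţă and Nussbaum (2018) treated models made of pure states. Lahiry and Nussbaum (2024) treated states of known rank with distinct nonzero eigenvalues. In both works the rank is constant over the model. When it varies, the quantum Fisher information is discontinuous (Šafránek, 2017). To our knowledge, the Le Cam limit of the full model at an arbitrary state has remained open.

The same geometry appears in variance components testing, and our starting point is its treatment by Guédon, Baey and Kuhn (2023). They write a covariance matrix as $\Lambda\Lambda^T$ with $\Lambda$ block triangular, and observe that vanishing columns of $\Lambda$ act only through their squares. Following Andrews (2000) and Cavaliere et al. (2020), they locate these columns by thresholding a preliminary estimate, and simulate from the thresholded model.

For a quantum state, a factor $\Lambda$ is a purification. It can be accessed, up to a random rotation, through the random purification channel of Tang, Wright and Zhandry (2025). That channel has been applied to tomography by Pelecanos et al. (2025) and to the Holevo bound by Zhou (2026). Spectral thresholding was used in tomography by Butucea, Guţă and Kypraios (2015).

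In this work we combine these ideas to obtain two main results. Theorem 1 gives the local equivalence at every state, with channels in both directions. The retained columns of $\Lambda$ produce a Gaussian shift, and the vanishing ones produce a Poisson model indexed by their square. The theorem also enlarges the known neighbourhoods for distinct eigenvalues, and allows $d$ to grow. Theorem 2 removes all prior knowledge of the state by shrinkage, uniformly over the state space.

## 2 Proposed methodology

### 2.1 Quantum statistical models

Let $d\ge2$ and $\mathbb M=\mathbb C^{d\times d}$, with inner product $\langle f,g\rangle=\operatorname{tr}(f^\dagger g)$, norm $|f|$ and operator norm $\|f\|$. A state is a matrix $\rho\succeq0$ of trace one. We observe $\rho^{\otimes n}$.

More generally, a model is a family of states of a system with a quantum part and a classical part. A channel is a completely positive trace preserving map. We write $D(\sigma,\sigma')=\frac12\|\sigma-\sigma'\|_1$. This distance is jointly convex and does not increase under channels.

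The Le Cam distance between two models $(\sigma_\theta)$ and $(\sigma'_\theta)$ is
$$
\Delta=\max\Big\{\inf_T\sup_\theta D(T\sigma_\theta,\sigma'_\theta),\ \inf_S\sup_\theta D(S\sigma'_\theta,\sigma_\theta)\Big\},
$$
where $T$ and $S$ range over channels. For a loss with values in $[0,1]$, a risk function attainable in one model is attainable in the other up to any error larger than $\Delta$.

The Bures distance between positive semi-definite matrices is
$$
d_B(\rho,\rho_0)=\min\{|\Lambda-\rho_0^{1/2}|:\ \Lambda\in\mathbb M,\ \Lambda\Lambda^\dagger=\rho\}.
$$

### 2.2 Local parameters and limit model

Fix a nonzero base point $\rho_0\succeq0$ of rank $r$. Its trace need not be one. We work in an eigenbasis of $\rho_0$, with eigenvalues $\lambda_1\ge\dots\ge\lambda_d$, and put
$$
\lambda=\lambda_r,\qquad s_i=\lambda_i^{1/2},\qquad s=\operatorname{diag}(s_1,\dots,s_r),\qquad\Lambda_0=\rho_0^{1/2}.
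$$
Matrices are split into blocks of sizes $r$ and $d-r$. Thus $\mathbb M=\mathbb M_{\cdot1}\oplus\mathbb M_{12}\oplus\mathbb M_{22}$, where $\mathbb M_{\cdot1}$ carries the first $r$ columns. Define the real spaces
$$
H=\{f\in\mathbb M_{\cdot1}:\Lambda_0f\text{ is Hermitian}\},\qquad
V=\{\Lambda_0A:\ A=-A^\dagger\text{ is supported on block }11\}.
$$
They are orthogonal for $\operatorname{Re}\langle\cdot,\cdot\rangle$, and their dimensions are $2rd-r^2$ and $r^2$. Hence $\mathbb M_{\cdot1}=H\oplus V$. Moreover $H=\{X\Lambda_0:X=X^\dagger\}$.

For $0<\kappa\le1/2$, let $\mathcal U(\rho_0,\kappa)$ be the set of states such that $d_B(\rho,\rho_0)\le\kappa\sqrt\lambda$.

**Proposition 1.** *For $\rho\in\mathcal U(\rho_0,\kappa)$, any factor of $\rho$ closest to $\Lambda_0$ has the form*
$$
\Lambda=\begin{pmatrix}\Lambda_{11}&0\\ \Lambda_{21}&\Lambda_{22}\end{pmatrix}=\Lambda_0+n^{-1/2}(h+g),\qquad h\in H,\quad g\in\mathbb M_{22}.
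$$
*The matrices $h$ and $\tau=gg^\dagger$ depend only on $\rho$. They satisfy*
$$
\tau=n(\rho_{22}-\rho_{21}\rho_{11}^{-1}\rho_{12}),\qquad |h|^2+\operatorname{tr}\tau=n\,d_B(\rho,\rho_0)^2,\qquad\operatorname{rank}\rho=r+\operatorname{rank}\tau .
$$

We use $(h,\tau)$ as local parameters. Put $\delta=h\Lambda_0+\Lambda_0h^\dagger$. The Gaussian state $\Phi(h)$ is the product of the following components:

- for $i\le r$, a real Gaussian variable with mean $\delta_{ii}$ and variance $\lambda_i$;
- for $i<j$ with $\lambda_i=\lambda_j>0$, a circular complex Gaussian variable with mean $\delta_{ji}$ and variance $\lambda_i$;
- for $i<j$ with $\lambda_i>\lambda_j$, a thermal mode with mean occupation $\lambda_j/(\lambda_i-\lambda_j)$, displaced by $\delta_{ji}/\sqrt{\lambda_i-\lambda_j}$.

For $\tau\succeq0$, the Poisson state (see Tsang, 2021) is
$$
\pi(\tau)=e^{-\operatorname{tr}\tau}\bigoplus_{N\ge0}\frac{\tau^{\otimes N}}{N!}.
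$$
It consists of a Poisson number of copies of $\tau/\operatorname{tr}\tau$. Our limit model is
$$
G_{\rho_0}(\rho)=\Phi(h)\otimes\pi(\tau).
$$

**Remark 1.** If $r=d$ there is no Poisson factor. On states of rank exactly $r$ it is trivial, since $\tau=0$. For diagonal states it is the classical Poisson approximation of rare multinomial cells.

### 2.3 Shrinkage procedure

In practice $\rho_0$ and $r$ are unknown. A raw pilot estimate is a poor base point, because its smallest eigenvalues may be pure noise. We therefore set them to zero, and place the threshold in a gap of the estimated spectrum.

Fix $b>1$, and let $c_j=b^j/\sqrt n$. Fix also a countable set of positive semi-definite matrices that approximates every such matrix within $n^{-1/2}$ in norm. This rounding only serves to make the output countable. The operations used below are defined in Section 3.

**Algorithm 1** (Shrinkage reduction to the limit model).

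1. Apply the channel of Proposition 3 to $\rho^{\otimes n}$.
2. Split off a fraction $1/b$ of the intensity, measure it by heterodyning, and multiply the outcome by $\sqrt{b/n}$ to obtain $\hat Y\in\mathbb M$. Amplify the remainder back to its initial intensity.
3. Round $(\hat Y\hat Y^\dagger)^{1/2}$ to a matrix $L$ of the countable set.
4. Find the smallest $j\in\{1,\dots,d+1\}$ such that $L$ has no eigenvalue in $(c_j,c_{j+1}]$.
5. Set to zero the eigenvalues of $L$ that are at most $c_j$. Call the result $\Lambda^*$, and put $\rho^*=(\Lambda^*)^2$.
6. Apply to the remainder the channel $T_{\rho^*}$ of Proposition 4. Return its output and $\rho^*$.

Step 4 always succeeds, since there are $d+1$ intervals and $d$ eigenvalues.

## 3 Theoretical results

### 3.1 Notations and theoretical setting

We use the bosonic Fock space over $\mathbb M$, with one annihilation operator $a_{ij}$ per entry. The coherent state of amplitude $\alpha\in\mathbb M$ is denoted by $|\alpha\rangle$. The fields
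$$
Q(f)=\sum_{ij}(\bar f_{ij}a_{ij}+f_{ij}a_{ij}^\dagger)
$$
satisfy $[Q(f),Q(f')]=2i\operatorname{Im}\langle f,f'\rangle$. In the state $|\alpha\rangle$, the expectation of $e^{iQ(f)}$ is $\exp(2i\operatorname{Re}\langle f,\alpha\rangle-|f|^2/2)$.

We rely on the following standard facts (Holevo, 2011; Weedbrook et al., 2012).

**(F1)** $D(|\alpha\rangle,|\beta\rangle)\le|\alpha-\beta|$. Translations of the amplitude, and the maps $\alpha\mapsto\alpha U$ with $U$ unitary, are implemented by unitary operators.

**(F2)** A beam splitter maps $|\alpha\rangle$ to $|\sqrt\eta\,\alpha\rangle\otimes|\sqrt{1-\eta}\,\alpha\rangle$. Heterodyning $|\alpha\rangle$ returns $\alpha+\xi$, where $\xi$ has independent standard complex Gaussian entries. In particular $E|\xi|^2=d^2$.

**(F3)** A product of $k$ thermal modes with mean occupation $\bar n$, displaced by $\alpha$, is at distance $1-(1+\bar n)^{-k}\le k\bar n$ from $|\alpha\rangle$. The quantum-limited amplifier maps $|\sqrt{1-\eta}\,\alpha\rangle$ to such a state with $\bar n=\eta/(1-\eta)$, hence to within $k\eta$ of $|\alpha\rangle$.

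**(F4)** Let $\varsigma$ be an antisymmetric form and $q$ a positive definite quadratic form on a finite-dimensional real space. Suppose that $q(f)+q(f')\ge2|\varsigma(f,f')|$ for all $f,f'$. Then there is a system of modes and classical variables with fields $\Xi(f)$ such that $[\Xi(f),\Xi(f')]=2i\varsigma(f,f')$. It has a state in which $e^{i\Xi(f)}$ has expectation $e^{-q(f)/2}$.

**Proposition 2.** *For $h\in H$ and $v\in V$, the restriction of the coherent state $|h+v\rangle$ on $\mathbb M_{\cdot1}$ to the algebra generated by $\{e^{iQ(f)}:f\in H\}$ is $\Phi(h)$.*

For a matrix $\tau\succeq0$ of any size, choose a square factor $\alpha$ with $\alpha\alpha^\dagger=\tau$, and define
$$
\omega(\tau)=\int|\alpha U\rangle\langle\alpha U|\,dU,
$$
where $dU$ is the Haar probability on the unitary group. This state does not depend on the chosen factor.

**Proposition 3.** *There are channels, independent of $\tau$, that map $\pi(\tau)$ exactly to $\omega(\tau)$ and back. There are also channels, independent of the state $\rho$, that map $\rho^{\otimes n}$ to $\omega(n\rho)$ and back with error at most $2d^2n^{-1/4}$.*

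Observing $n$ copies is thus nearly the same as observing the amplitude $\sqrt n\Lambda$ after an unknown rotation of its columns. It remains to remove this nuisance rotation.

### 3.2 Equivalence around a known base point

Put
$$
\eta=\max\{(n\lambda)^{-1/4},\ (\kappa/d)^{2/3}\}.\tag{1}
$$

**Proposition 4.** *There are channels $T_{\rho_0}$ and $S_{\rho_0}$, depending only on $(\rho_0,n,\kappa)$, such that for all $\rho\in\mathcal U(\rho_0,\kappa)$,*
$$
D\{T_{\rho_0}\omega(n\rho),G_{\rho_0}(\rho)\}\le17d^2\eta,\qquad
D\{S_{\rho_0}G_{\rho_0}(\rho),\omega(n\rho)\}\le2d^2\eta .
$$

We can now state our first main result.

**Theorem 1.** *For every $d\ge2$, $n\ge1$, nonzero $\rho_0\succeq0$ and $0<\kappa\le1/2$, the Le Cam distance between the models $\rho^{\otimes n}$ and $G_{\rho_0}(\rho)$, indexed by $\rho\in\mathcal U(\rho_0,\kappa)$, is at most*
$$
20\,d^2\max\{(n\lambda)^{-1/4},\ (\kappa/d)^{2/3}\}.
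$$

**Remark 2.** The bound involves the spectrum only through the smallest nonzero eigenvalue. For a fixed $\rho_0$, it tends to zero for every sequence $\kappa_n\to0$, however slow. In general it tends to zero when $d^8=o(n\lambda)$ and $d^2\kappa\to0$.

The convergence to a fixed limit experiment follows. Let $\rho_0$ be a state. For $h\in H$ with $\operatorname{Re}\langle\Lambda_0,h\rangle=0$, and $\tau\succeq0$ in $\mathbb M_{22}$, define
$$
\rho_n(h,\tau)=\frac{\Lambda\Lambda^\dagger}{|\Lambda|^2},\qquad\Lambda=\Lambda_0+n^{-1/2}(h+\tau^{1/2}).
$$

**Corollary 1.** *For every state $\rho_0$ and every $R$, the Le Cam distance between the models $\rho_n(h,\tau)^{\otimes n}$ and $\Phi(h)\otimes\pi(\tau)$, indexed by $|h|^2+\operatorname{tr}\tau\le R^2$, is $O(n^{-1/4})$.*

**Remark 3.** In this corollary the sum of the $r$ real Gaussian variables is standard normal, whatever the parameter. Subtracting $\lambda_i$ times this sum from the $i$th variable gives a vector independent of the sum, with covariance $\lambda_i1_{i=j}-\lambda_i\lambda_j$. For distinct positive eigenvalues we thus recover the limit of Kahn and Guţă (2009).

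### 3.3 Extension to an unknown base point

Let $p_\rho$ be the law of $\rho^*$ when steps 3 to 5 of Algorithm 1 are applied to $\hat Y=\rho^{1/2}+\sqrt{b/n}\,\xi$. Take $\kappa=2\sqrt d/b$, and define the two-stage model
$$
\mathcal S_n(\rho)=\bigoplus_{\rho^*}p_\rho(\rho^*)\,G_{\rho^*}(\rho).
$$
One first observes the classical variable $\rho^*$, and then the limit model based at $\rho^*$. If $\rho^*=0$ or $\rho\notin\mathcal U(\rho^*,\kappa)$, the state $G_{\rho^*}(\rho)$ is replaced by an arbitrary fixed one.

**Theorem 2.** *Suppose that $b\ge4\sqrt d$ and $2\sqrt d\,b^{d+1}<\sqrt n$. The Le Cam distance between the models $\rho^{\otimes n}$ and $\mathcal S_n(\rho)$, indexed by all states $\rho$, is at most $34\,d^2b^{-2/3}$. Algorithm 1 achieves this bound in the forward direction. Moreover, for every $\rho$, with $p_\rho$-probability at least $1-4d^2/b$,*
$$
\rho^*\ne0,\qquad\rho\in\mathcal U(\rho^*,\kappa),\qquad|h|^2+\operatorname{tr}\tau\le4d\,b^{2d+2}.
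$$

For fixed $d$, the sequence $b=b_n$ may diverge arbitrarily slowly. Uniformly over all states, the data then reduce to a classical pilot, a Gaussian shift, and a number of residual copies that grows as slowly as we wish.

### 3.4 Consistency of the bootstrap procedure

We build an estimator from the output of Algorithm 1. Read the classical components of the Gaussian part and heterodyne its modes. This gives an estimate of $\delta$, hence an estimate $\hat h\in H$. Put
$$
\hat\Lambda=\frac{\Lambda^*+n^{-1/2}\hat h}{|\Lambda^*+n^{-1/2}\hat h|},\qquad\hat\rho=\hat\Lambda\hat\Lambda^\dagger .
$$
For a matrix $\sigma\succeq0$ of rank $k\geq1$, with eigenvalues $\mu_1\ge\dots\ge\mu_d$, let $\mathcal L(\sigma)$ be the law of
$$
\tfrac14\chi^2_{k-1}+\sum_{i\le k,\ i<j\le d}\frac{\mu_i}{\mu_i+\mu_j}E_{ij}.
$$
Here the $E_{ij}$ are standard exponential variables, and all the variables are independent. The bootstrap law is $\mathcal L(\rho^*)$.

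**Corollary 2.** *Fix $d$, and let $b_n\to\infty$ with $b_n^{d+2}/\sqrt n\to0$. For every state $\rho$, the statistic $n\,d_B(\hat\rho,\rho)^2$ converges in law to $\mathcal L(\rho)$, and $\mathcal L(\rho^*)$ converges weakly to $\mathcal L(\rho)$ in probability. Hence the Bures ball around $\hat\rho$ calibrated by the $(1-\alpha)$ quantile of $\mathcal L(\rho^*)$ has limiting coverage $1-\alpha$.*

**Remark 4.** Shrinkage matters here. If $\rho$ has rank $r<d$, evaluating $\mathcal L$ at a consistent estimate of full rank adds at least an independent $\frac14\chi^2_{d-r}$ term. The resulting bootstrap law is inconsistent.

## 4 Examples

### 4.1 Extreme spectra

At $\rho_0=I/d$, all the components of $\Phi(h)$ are classical. The limit experiment is the observation of $\delta$ plus a matrix from the Gaussian unitary ensemble.

At a pure qubit state, the informative part of the limit is one coherent mode and an independent Poisson count. The mode locates the direction of the state, and the count measures its impurity at scale $1/n$.

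For a mixed qubit with Bloch vector of length $\ell<1$, the mean of $\mathcal L(\rho)$ is $(3+2\ell)/4$. This agrees with the optimal constant of Bagan et al. (2006).

### 4.2 Testing the rank

Consider the hypothesis $\operatorname{rank}\rho\le k$ near a state of rank $r\le k$. In local parameters it reads $\operatorname{rank}\tau\le k-r$. By Corollary 1, the local problem reduces to testing this condition on $\pi(\tau)$. The $k-r$ untested null eigenvalues thus change the limit problem, as untested null variances do in mixed models.

When $r=k$, the null state $\pi(0)$ is the event $N=0$. The local power envelope at level $\alpha$ is then $1-(1-\alpha)e^{-\operatorname{tr}\tau}$.

## 5 Discussion

Theorems 1 and 2 place no condition on the multiplicities or on the rank of the unknown state. A fixed threshold would not give the uniformity of Theorem 2, since eigenvalues could lie close to it on both sides. Placing the threshold in an empirical gap avoids this, and the Poisson factor keeps the information carried by the directions that were shrunk.

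Several questions remain. We do not claim that the exponents or the dependence on $d$ are optimal. Corollary 2 is pointwise in $\rho$, because its estimator ignores the Poisson factor. Finally, our channels act jointly on all the copies, and we have not studied their implementation or their numerical performance.

## A Supplementary material

### A.1 Proof of Proposition 1

The factors of $\rho$ are the matrices $\rho^{1/2}U$ with $U$ unitary. Minimizing $|\Lambda-\Lambda_0|$ amounts to maximizing $\operatorname{Re}\operatorname{tr}(\Lambda_0\Lambda)$. By the polar decomposition, the maximum is attained exactly when $\Lambda_0\Lambda\succeq0$. The last $d-r$ rows of $\Lambda_0\Lambda$ vanish, so this forces $\Lambda_{12}=0$ and $s\Lambda_{11}\succeq0$. This gives the stated form, with $h\in H$.

Since $\|\Lambda_{11}-s\|\le\sqrt\lambda/2$, the block $\Lambda_{11}$ is invertible. Identifying the blocks of $\rho=\Lambda\Lambda^\dagger$ gives
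$$
s\Lambda_{11}=(s\rho_{11}s)^{1/2},\qquad\Lambda_{21}=\rho_{21}(\Lambda_{11}^\dagger)^{-1},\qquad\Lambda_{22}\Lambda_{22}^\dagger=\rho_{22}-\rho_{21}\rho_{11}^{-1}\rho_{12}.
$$
All the claims follow. ∎

### A.2 Proof of Proposition 2

Since $V$ is orthogonal to $H$, the characteristic function on $H$ does not depend on $v$. We may therefore take $v=0$.

Write $f=X\Lambda_0$ with $X$ Hermitian. The fields $Q(f)$ are spanned by the operators $s_i(a_{ii}+a_{ii}^\dagger)$ for $i\le r$, and by the real and imaginary parts of
$$
B_{ij}=s_ia_{ji}+s_ja_{ij}^\dagger,\qquad i\le r,\ i<j .
$$
Different operators in this list involve different modes, so the restricted state is a product. The diagonal operators have mean $\delta_{ii}$ and variance $\lambda_i$.

The operator $B_{ij}$ has mean $s_ih_{ji}+s_j\bar h_{ij}=\delta_{ji}$, and $[B_{ij},B_{ij}^\dagger]=\lambda_i-\lambda_j$. After centring, $B_{ij}^\dagger B_{ij}$ has expectation $\lambda_j$ and $B_{ij}^2$ has expectation zero. If $\lambda_i=\lambda_j$, then $B_{ij}$ is the stated classical variable. Otherwise $B_{ij}/\sqrt{\lambda_i-\lambda_j}$ is the annihilation operator of the stated thermal mode. ∎

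### A.3 Proof of Proposition 3

We first recall the random purification channel, in the form given by Girardi, Mele and Lami (2025). Let $[\alpha]$ be the rank one operator $\operatorname{vec}(\alpha)\operatorname{vec}(\alpha)^\dagger$ on two registers, so that $\operatorname{tr}_2[\alpha]=\alpha\alpha^\dagger$. Put $R_N=\int[U]^{\otimes N}dU$.

We have $\operatorname{tr}_2R_N=I$, so $X\mapsto R_N^{1/2}(X\otimes I)R_N^{1/2}$ is a channel into the symmetric subspace. By Haar invariance, $R_N$ commutes with $M^{\otimes N}\otimes I$ for every unitary $M$. By analytic continuation, the same holds for every matrix $M$. The channel therefore maps $\tau^{\otimes N}$ to $\int[\tau^{1/2}U]^{\otimes N}dU$. The partial trace reverses this.

The Haar average includes an average over the global phase, which removes coherences between different particle numbers. Hence
$$
\omega(\tau)=e^{-\operatorname{tr}\tau}\bigoplus_N\frac1{N!}\int[\tau^{1/2}U]^{\otimes N}dU .
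$$
Applying the above channels for each $N$ proves the first claim.

For the second claim, we may assume $n\ge2$. Put $\epsilon=n^{-1/4}$. Given $\rho^{\otimes n}$, draw $N$ from the Poisson law with mean $(1-\epsilon)n$, and keep $N$ copies. By Chebyshev's inequality, $N>n$ has probability at most $n^{-1/2}$. Up to this error we obtain $\pi\{(1-\epsilon)n\rho\}$, hence $\omega\{(1-\epsilon)n\rho\}$. By (F3), amplification then gives $\omega(n\rho)$ with a further error of at most $d^2\epsilon$.

Conversely, amplify $\omega(n\rho)$ to $\omega\{n\rho/(1-\epsilon)\}$, with error at most $d^2\epsilon$. Pass to the Poisson state and keep $n$ copies. Fewer than $n$ are available with probability at most $n^{-1/2}$. ∎

### A.4 Proof of Proposition 4

We may assume $\eta<1$, since otherwise the bounds are trivial. By (1),
$$
(n\lambda)^{-1/2}\le\eta^2,\qquad\kappa\le d\,\eta^{3/2}.\tag{2}
$$
Let $\alpha=\sqrt n\Lambda_0+h+g$ be the amplitude given by Proposition 1. Then $\alpha\alpha^\dagger=n\rho$ and $|h+g|\le\kappa\sqrt{n\lambda}$.

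**Construction of $T_{\rho_0}$.** The channel performs four operations. Measuring a small fraction and amplifying the rest is a device also used by Yang et al. (2018).

1. Split off a fraction $\eta$ of the intensity, heterodyne it, and divide the outcome by $\sqrt\eta$ to obtain $Y$. Amplify the remainder.
2. Choose, measurably, a unitary $\hat U$ maximizing $\operatorname{Re}\operatorname{tr}(\Lambda_0Y\hat U^\dagger)$.
3. Transform the amplitude of the remainder by $\beta\mapsto\beta\hat U^\dagger-\sqrt n\Lambda_0$.
4. On $\mathbb M_{\cdot1}$, restrict to the fields indexed by $H$. Discard $\mathbb M_{12}$. On $\mathbb M_{22}$, apply a Haar random right rotation, followed by the channel from $\omega$ to $\pi$.

By convexity, it suffices to treat the input $|\alpha U\rangle$ for a fixed unitary $U$. Then $Y=(\alpha+\xi')U$, where $E|\xi'|^2=d^2/\eta$. The amplified remainder is independent of $Y$, and lies within $d^2\eta$ of $|\alpha U\rangle$. Up to this error, the state after operation 3 is coherent with amplitude
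$$
\alpha W-\sqrt n\Lambda_0,\qquad W=U\hat U^\dagger .
$$

*Accuracy of the alignment.* Put $K=W-I$. This matrix is normal, and $K+K^\dagger=-KK^\dagger$. Comparing $\hat U$ with $U$ in operation 2 gives
$$
\operatorname{Re}\operatorname{tr}\{\Lambda_0(\alpha+\xi')K\}\ge0 .\tag{3}
$$
We have $\Lambda_0\alpha=\Lambda_0(\sqrt nI+X)\Lambda_0$, where $X=h_{11}s^{-1}$ is placed in block $11$. The matrix $X$ is Hermitian and $\|X\|\le\kappa\sqrt n$. Thus $\Lambda_0\alpha\succeq\frac12\sqrt n\,\rho_0$, and
$$
\operatorname{Re}\operatorname{tr}(\Lambda_0\alpha K)=-\tfrac12\operatorname{tr}(\Lambda_0\alpha KK^\dagger)\le-\tfrac14\sqrt n\,|\Lambda_0K|^2 .
$$
By normality, $|K\Lambda_0|=|\Lambda_0K|$. The noise term in (3) is therefore at most $|\xi'|\,|\Lambda_0K|$. We conclude that
$$
\sqrt n\,|\Lambda_0K|\le t:=4|\xi'|,\qquad Et^2=16d^2/\eta .\tag{4}
$$

Let $P$ be the projection on the first $r$ coordinates. By (4) and normality,
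$$
|KP|=|PK|\le u:=t/\sqrt{n\lambda}.
$$
In particular $|W_{21}|\le u$. Since $W_{22}W_{22}^\dagger=I-W_{21}W_{21}^\dagger$, the singular values $\sigma_i$ of $W_{22}$ satisfy
$$
\sum_i(1-\sigma_i)^2\le\sum_i(1-\sigma_i^2)\le u^2 .
$$
So $W_{22}$ is within $u$ of a unitary $U'$, and $|W-\operatorname{diag}(I,U')|\le2u$.

*The aligned amplitude.* We have $\alpha W-\sqrt n\Lambda_0=\sqrt n\Lambda_0K+(h+g)W$. The second term is within $2u\kappa\sqrt{n\lambda}=2\kappa t$ of $h+gU'$. The first term decomposes as
$$
\sqrt n\Lambda_0K=\sqrt n\Lambda_0K(I-P)+\tfrac12\sqrt n\Lambda_0P(K-K^\dagger)P-\tfrac12\sqrt n\Lambda_0KK^\dagger P .
$$
The first piece belongs to $\mathbb M_{12}$, the second belongs to $V$, and the third has norm at most $tu/2$. The amplitude is therefore $h+gU'+v+e$, where
$$
v\in V\oplus\mathbb M_{12},\qquad|e|\le2\kappa t+\frac{t^2}{2\sqrt{n\lambda}} .
$$
By Propositions 2 and 3, operation 4 maps $|h+gU'+v\rangle$ exactly to $\Phi(h)\otimes\pi(\tau)$. By (F1), (4) and (2), the total error is at most
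$$
d^2\eta+\frac{8\kappa d}{\sqrt\eta}+\frac{8d^2}{\eta\sqrt{n\lambda}}\le17d^2\eta .
$$

**Construction of $S_{\rho_0}$.** We first extend $\Phi(h)$ to a state of all the modes in $\mathbb M_{\cdot1}$. For $f\in\mathbb M_{\cdot1}$, write $f=f_H+f_V$, and set
$$
\varsigma(f,f')=\operatorname{Im}\langle f,f'\rangle-\operatorname{Im}\langle f_H,f'_H\rangle,\qquad
q(f)=\eta|f_H|^2+(1+\eta+\eta^{-1})|f_V|^2 .
$$
Then
$$
2|\varsigma(f,f')|\le2|f_H||f'_V|+2|f_V||f'_H|+2|f_V||f'_V|\le q(f)+q(f').
$$
Adjoin an independent system with fields $\Xi$ as in (F4). The operators $e^{iQ(f_H)}\otimes e^{i\Xi(f)}$ satisfy the Weyl relations of $\mathbb M_{\cdot1}$. By the Stone–von Neumann theorem they define $rd$ modes, which we keep as the output. This is a channel, and it does not depend on $h$.

The characteristic function of the output is
$$
\exp\Big\{2i\operatorname{Re}\langle f,h\rangle-\tfrac12(1+\eta)|f|^2-\tfrac1{2\eta}|f_V|^2\Big\}.
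$$
The output is thus a product of thermal modes with mean occupation $\eta/2$, displaced by $h+v$. Here $v$ is a centred Gaussian vector in $V$ with variance $1/(4\eta)$ per real coordinate, so that $E|v|^2=r^2/(4\eta)$. By (F3), the output is within $d^2\eta/2$ of the mixture over $v$ of the states $|h+v\rangle$.

Next, put the vacuum on $\mathbb M_{12}$, convert $\pi(\tau)$ to $\omega(\tau)$ on $\mathbb M_{22}$, and translate by $\sqrt n\Lambda_0$. Up to the previous error, we obtain a mixture of coherent states with amplitudes
$$
\beta=\sqrt n\Lambda_0+h+v+gU',\qquad U'\text{ unitary}.
$$
Write $v=\sqrt n\Lambda_0A$, with $A$ anti-Hermitian and supported on block $11$. Then $\|A\|\le|v|/\sqrt{n\lambda}$. The matrix $W=e^A\operatorname{diag}(I,U')$ is unitary, and
$$
\alpha W-\beta=\sqrt n\Lambda_0(e^A-I-A)+h(e^A-I).
$$
For real $x$ we have $|e^{ix}-1-ix|\le x^2/2$ and $|e^{ix}-1|\le|x|$. Factoring $A$ out of the first term, we obtain
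$$
|\alpha W-\beta|\le\tfrac12|v|\,\|A\|+|h|\,\|A\|\le\frac{|v|^2}{2\sqrt{n\lambda}}+\kappa|v| .
$$

Finally, apply a Haar random right rotation. It maps every state $|\alpha W\rangle$ to $\omega(n\rho)$. By (F1) and (2), the total error is at most
$$
\frac{d^2\eta}2+\frac{d^2}{8\eta\sqrt{n\lambda}}+\frac{\kappa d}{2\sqrt\eta}\le2d^2\eta .\qquad∎
$$

### A.5 Proof of Theorem 1 and Corollary 1

If $\mathcal U(\rho_0,\kappa)$ is not empty, then $\sqrt\lambda\le|\Lambda_0|\le1+\sqrt\lambda/2$. Hence $\lambda\le4$ and $n^{-1/4}\le\sqrt2\,\eta$. Composing the channels of Propositions 3 and 4 gives an error of at most $(17+2\sqrt2)d^2\eta\le20d^2\eta$ in each direction. This proves the theorem.

For the corollary, put $c=1/|\Lambda|$. Since $|\Lambda|^2=1+(|h|^2+\operatorname{tr}\tau)/n$, we have $0\le1-c\le R^2/(2n)$. For large $n$ we have $\Lambda_0\Lambda\succeq0$, so $c\Lambda$ is a closest factor of $\rho_n(h,\tau)$. The local parameters of this state are therefore
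$$
h_n=ch+\sqrt n(c-1)\Lambda_0,\qquad\tau_n=c^2\tau .
$$
By (F1) and Propositions 2 and 3,
$$
D\{\Phi(h_n)\otimes\pi(\tau_n),\Phi(h)\otimes\pi(\tau)\}\le|h_n-h|+(1-c)R=O(n^{-1/2}).
$$
It remains to apply Theorem 1 with $\kappa=2R/\sqrt{n\lambda}$. ∎

### A.6 Proof of Theorem 2

**The pilot.** With $\hat Y=\rho^{1/2}+\sqrt{b/n}\,\xi$, we have $d_B(\rho,L^2)\le(\sqrt b\,|\xi|+1)/\sqrt n$. Let $\mathcal A$ be the event $|\xi|^2\le b/4$. By Markov's inequality its complement has probability at most $4d^2/b$. On $\mathcal A$,
$$
d_B(\rho,L^2)\le c_1,\qquad d_B(\rho,\rho^*)\le c_1+\sqrt d\,c_j\le2\sqrt d\,c_j<1 .\tag{5}
$$
The last inequality shows that $\rho^*\neq0$.

By the choice of $j$, the smallest nonzero eigenvalue $\lambda$ of $\rho^*$ satisfies $\sqrt\lambda>bc_j$. Hence $\rho\in\mathcal U(\rho^*,2\sqrt d/b)$ and $n\lambda\ge b^4$. The quantity (1) is then at most $(2/b)^{2/3}$. Proposition 1 and (5) also give $|h|^2+\operatorname{tr}\tau\le4d\,b^{2d+2}$.

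**Forward direction.** The assumptions imply $n^{-1/4}\le1/b$, so step 1 of Algorithm 1 costs at most $2d^2/b$.

Consider the input $|\sqrt n\rho^{1/2}U\rangle$ in step 2. The pilot is $\hat Y=\rho^{1/2}U+\sqrt{b/n}\,\xi$. The law of $\hat Y\hat Y^\dagger$ does not depend on $U$, so $\rho^*$ has law $p_\rho$. The amplified remainder is independent of the pilot, and lies within $d^2/b$ of the input. Averaging over $U$, the joint state is within $d^2/b$ of
$$
\bigoplus_{\rho^*}p_\rho(\rho^*)\,\omega(n\rho).
$$
We apply Proposition 4 for each $\rho^*$ such that $\rho^*\ne0$ and $\rho\in\mathcal U(\rho^*,\kappa)$. The other values have total probability at most $4d^2/b$. The total error is at most
$$
7d^2/b+17d^2(2/b)^{2/3}\le34\,d^2b^{-2/3}.
$$

**Reverse direction.** Read $\rho^*$, apply $S_{\rho^*}$, forget $\rho^*$, and apply the reverse channel of Proposition 3. The error is at most $4d^2/b+2d^2(2/b)^{2/3}+2d^2/b$, which is smaller. ∎

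### A.7 Proof of Corollary 2

By Theorem 2 we may work in the model $\mathcal S_n$, on the event $\mathcal A$. Let $r$ be the rank of $\rho$. By (5) and Weyl's inequality, the eigenvalues of $L$ are within $c_1$ of those of $\rho^{1/2}$. For large $n$, the $d-r$ smallest are at most $c_1$ and the others exceed $c_{d+2}$.

Hence $j=1$, $\operatorname{rank}\rho^*=r$ and $\rho^*\to\rho$. It follows that $\mathcal L(\rho^*)\to\mathcal L(\rho)$. By Proposition 1 we also have $\tau=0$, so $\Lambda=\Lambda^*+n^{-1/2}h$ is a factor of $\rho$.

Condition on $\rho^*$, and let $\lambda_i$ be its eigenvalues. The measurement returns $\delta_{ii}$ with variance $\lambda_i$, and $\delta_{ji}$ with complex variance $\lambda_i$ for $i<j$. The errors are independent and Gaussian. Writing $h=X\Lambda^*$ gives
$$
|h|^2=\sum_{i\le r}\frac{\delta_{ii}^2}{4\lambda_i}+\sum_{i\le r,\ i<j}\frac{|\delta_{ji}|^2}{\lambda_i+\lambda_j}.
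$$
So $Z=\hat h-h$ is a centred Gaussian vector in $H$, with variance $1/4$ in each of the $r$ diagonal directions. The matrix $\Lambda^*$ lies in the span of these directions. Let $Z^\perp$ be the projection of $Z$ orthogonally to $\Lambda^*$. Then $|Z^\perp|^2$ has law $\mathcal L(\rho^*)$.

Since $|\Lambda|=1$ and $\Lambda-\Lambda^*\to0$, the normalization in the definition of $\hat\Lambda$ gives
$$
\hat\Lambda=\Lambda+n^{-1/2}Z^\perp+o_p(n^{-1/2}).
$$
Both matrices belong to $\mathbb M_{\cdot1}$. Thus $d_B(\hat\rho,\rho)$ is the distance from $\hat\Lambda$ to the orbit of $\Lambda$ under right multiplication by $r\times r$ unitary matrices.

This orbit is a compact smooth manifold, determined by $\rho$ up to an isometry. Its tangent space at $\Lambda$ differs by $o(1)$ from $V$, which is orthogonal to $Z^\perp$. Therefore
$$
n\,d_B(\hat\rho,\rho)^2=|Z^\perp|^2+o_p(1).
$$
The law $\mathcal L(\rho)$ has a positive density on $(0,\infty)$, so the statement on coverage follows. ∎
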